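\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Entire solutions and the volume spectrum]{Entire solutions to the Allen-Cahn equation with natural energy growth and the volume spectrum of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a non-perturbative existence theory for bounded solutions of $\Delta u+u-u^3=0$ in $\R^{N+1}$ whose energy in $B_R$ grows like $R^N$. It holds in every dimension and uses no spatial symmetry. We prove that any $p$ odd conditions, for instance vanishing at $p$ prescribed points, are met by a solution whose density at infinity is at most the normalised $p$-width of the sphere $S^N$. Conversely, the vanishing order of a solution is at most a dimensional constant times its density. As a consequence, the set of solutions of density at most $k$ has genus at least the dimension of the harmonic polynomials of degree at most $k$, and at most a dimensional constant times this number. In the plane the two numbers are equal.
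\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about bounded solutions of the Allen-Cahn equation
\begin{equation}\label{AC}
-\Delta u=u-u^3\quad\hbox{in}\quad\R^{N+1},\qquad N\ge1,
\end{equation}
which are the critical points of the phase transition energy
$$E(u,\Omega):=\int_\Omega e(u),\qquad e(u):=\frac12|\nabla u|^2+W(u),\qquad W(u):=\frac14(1-u^2)^2.$$
The basic example is $v_\star(t):=\tanh(t/\sqrt2)$, whose energy is $c_\star:=\int_\R(v_\star')^2$. Let $\M$ be the set of solutions of \eqref{AC} with $|u|\le1$, with the topology of locally uniform convergence. By Modica's monotonicity formula \cite{Mo1,Mo2}, for $u\in\M$ the ratio
$$\Theta(u,R):=\frac{E(u,B_R)}{c_\star|B^N|R^N}$$
is nondecreasing in $R$, where $|B^N|$ is the volume of the unit ball of $\R^N$. Its limit $\Theta(u)\in[0,\infty]$ is the \emph{density} of $u$, and it does not depend on the centre of the balls. We set
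$$\M_\Lambda:=\{u\in\M:\ \Theta(u)\le\Lambda\}.$$
Solutions of finite density are said to have \emph{natural energy growth}. They are the counterpart of complete minimal hypersurfaces with Euclidean volume growth, and their blow-downs are minimal cones \cite{HT}.

Much of the work on \eqref{AC} has been driven by De Giorgi's conjecture, according to which monotone solutions are one-dimensional if $N\le7$. It was proved for $N=1,2$ in \cite{GhG,AmCa}, and under a condition at infinity in \cite{Sa}, while it fails for $N\ge8$ \cite{DKW1}. Recent preprints classify stable solutions in $\R^3$ \cite{CFFFS,LLW1}, and in $\R^{N+1}$ with $N\le6$ either for finite density \cite{LLW2} or with no energy assumption \cite{OA}. Moreover, for $3\le N\le6$, solutions with finite density and finite Morse index are one-dimensional \cite{FS,LLW2}.

Much less is known when no bound on the Morse index is imposed. There are multiple-end solutions in the plane \cite{ACM,DKPW,KLP}, solutions near minimal surfaces of finite total curvature in $\R^3$ \cite{DKW2}, saddle-shaped solutions \cite{CT}, and solutions asymptotic to minimising cones \cite{PW,LWW}. Agudelo, Kowalczyk and Rizzi \cite{AKR} and Agudelo and Rizzi \cite{AR} constructed $O(m)\times O(n)$-invariant solutions with several layers near a Lawson cone. In \cite{AR} it is shown that these have infinite Morse index, although their density is finite. The solutions with prescribed nodal topology in \cite{EP} decay at infinity, so their density is infinite.

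As far as we know, all the examples of finite density come from a symmetry reduction, from the perturbation of a given minimal hypersurface or solution of the Toda system, or from such solutions by continuation or comparison. This leaves open the question of how large $\M_\Lambda$ is. We answer it, up to a dimensional constant, in every dimension.

The answer involves Gromov's \emph{volume spectrum} $\omega_1\le\omega_2\le\cdots$ of the unit sphere $S^N$ (see \cite{Gr,Gu,MN,LMN} and Subsection \ref{ss-data}). For $N=1$ we put $\omega_p:=2\lceil p/2\rceil$. Let
$$h(k):=\binom{N+k}{N}+\binom{N+k-1}{N}$$
be the dimension of the space of harmonic polynomials of degree at most $k$ in $\R^{N+1}$. It grows like $k^N$, and
\begin{equation}\label{poly}
\omega_p\le k\,|S^{N-1}|\qquad\hbox{for}\quad p<h(k).
\end{equation}
We can now state the existence theorem.

\begin{theorem}\label{th-main}
Let $N,p\ge1$ and let $\Phi:\M\to\R^p$ be continuous, with $\Phi(-u)=-\Phi(u)$. Then \eqref{AC} has a solution $u$ such that
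\begin{itemize}
\item[i.] $u$ is smooth and $|u|\le1$;
\item[ii.] $\Phi(u)=0$;
\item[iii.] $\Theta(u)\le\omega_p/|S^{N-1}|$, that is, for every $\xi\in\R^{N+1}$ and $R>0$,
$$\int_{B_R(\xi)}\Big(\frac12|\nabla u|^2+\frac14(1-u^2)^2\Big)\le\frac{c_\star\,\omega_p}{N}\,R^N.$$
\end{itemize}
In particular, any $h(k)-1$ points of $\R^{N+1}$ lie on the nodal set of a solution of density at most $k$.
\end{theorem}

\begin{remark}
The bound does not depend on the position of the points. For $k=1$ the last statement says that $N+1$ points lie on a hyperplane. In $\R^3$, density $k$ is enough for any $k^2+2k$ points. The map $\Phi$ may also involve derivatives of $u$, or integrals of $u$ against finite measures.
\end{remark}

The next result goes in the opposite direction. It shows that the density controls the local behaviour of a solution in the way the degree does for a polynomial.

\begin{theorem}\label{th-order}
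There is a constant $C_N$, depending only on $N\ge1$, such that the following hold.
\begin{itemize}
\item[i.] If $u\in\M$ has finite density, its vanishing order at any point is at most $C_N\Theta(u)$.
\item[ii.] For every $\Lambda\ge0$ there is a set of $h(\lfloor C_N\Lambda\rfloor)$ points on which no element of $\M_\Lambda$ vanishes identically.
\end{itemize}
\end{theorem}

Thus the least density needed to pass through an arbitrary set of $p$ points is of order exactly $p^{1/N}$.

The set $\M_\Lambda$ is compact and symmetric, and it does not contain $0$. For a set $K$ with these properties, the \emph{genus} $\gamma(K)$ is the least $m$ for which there is an odd continuous map $K\to\R^m\setminus\{0\}$. The unit sphere of a $d$-dimensional space has genus $d$, and the covering dimension of $K$ is at least $\gamma(K)-1$.

\begin{theorem}\label{th-genus}
Let $N\ge1$ and $\Lambda\ge1$.
\begin{itemize}
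\item[i.] We have $h(\lfloor\Lambda\rfloor)\le\gamma(\M_\Lambda)\le h(\lfloor C_N\Lambda\rfloor)$. In particular $\gamma(\M_\Lambda)$ is comparable to $\Lambda^N$.
\item[ii.] If $N=1$, then $\gamma(\M_\Lambda)=h(\lfloor\Lambda\rfloor)=2\lfloor\Lambda\rfloor+1$. Hence in the plane the bound in Theorem \ref{th-main} is optimal for every $p$.
\item[iii.] If $N\ge2$, there are $c,k_0>0$, depending only on $N$, with the following property. For each integer $k\ge k_0$ there is a compact symmetric set $K\subset\M_k$ with $\gamma(K)\ge h(k)/2$, whose elements have density at least $ck$ and are not invariant under any one-parameter group of Euclidean motions.
\end{itemize}
\end{theorem}

\begin{remark}
Point i. is a nonlinear version of the estimate of Colding and Minicozzi \cite{CoMi} for harmonic functions of polynomial growth, with the density in place of the growth rate. For $3\le N\le6$, the results of \cite{FS,LLW2} recalled above imply that all the solutions in point iii. have infinite Morse index. So the phenomenon found in \cite{AR} occurs there in families of dimension at least of order $k^N$, with no continuous symmetry. None of the 2026 preprints is used in our proofs.
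\end{remark}

\begin{remark}
Our method bounds the density, but it does not prescribe the blow-down cone. For $N\ge2$ we do not know whether the constant $\omega_p$ in Theorem \ref{th-main} is optimal for every $p$.
\end{remark}

In the sharp interface limit we obtain a ham sandwich theorem for minimal hypersurfaces. The case $p=N+1$ is the classical one, and the version for algebraic hypersurfaces is due to Stone and Tukey \cite{ST}.

\begin{corollary}\label{cor-ham}
Let $f_1,\dots,f_p\in L^1(\R^{N+1})$. Then there are a set $A$ of locally finite perimeter and a stationary integral $N$-varifold $V$ in $\R^{N+1}$ such that
$$\int_Af_i=\int_{\R^{N+1}\setminus A}f_i\quad(1\le i\le p),\qquad \|V\|(B_R(\xi))\le\frac{\omega_p}{N}R^N\quad\hbox{for all }\xi,R,$$
and the reduced boundary of $A$ is, up to an $\mathcal H^N$-null set, the set where $V$ has odd multiplicity.
\end{corollary}

To prove Theorem \ref{th-main} we solve the Dirichlet problem in a large ball, with boundary data ranging in an almost optimal $p$-sweepout of the boundary sphere. A Borsuk-Ulam argument gives a solution with $\Phi=0$, but it gives no variational information about this solution. The key point is that none is needed: \emph{every} solution in the ball has its density bounded, at all scales, by the energy of its boundary datum on the sphere.

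The use of degree theory in large balls to pass through prescribed points goes back to Chodosh and Ketover \cite{CK} and Mazet and Rosenberg \cite{MR}, who found minimal planes through up to three points in asymptotically flat three-manifolds. The sweepouts come from the min-max theory on closed manifolds of Gaspar and Guaraco \cite{GaG} and Dey \cite{Dey}. Theorem \ref{th-order} rests on a variant of Poon's Gaussian frequency function \cite{Po}; see \cite{Ku} for frequency estimates for the Ginzburg-Landau equation. The count in the plane is a Lusternik-Schnirelmann argument, close in spirit to the computation of the widths of $S^2$ by Chodosh and Mantoulidis \cite{CM}.

Section \ref{s-ball} contains the energy estimate in a ball. Theorem \ref{th-main} and Corollary \ref{cor-ham} are proved in Section \ref{s-main}, Theorem \ref{th-order} in Section \ref{s-order}, and Theorem \ref{th-genus} in Section \ref{s-genus}.

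\section{Solutions in a ball: gradient bound and monotonicity}\label{s-ball}

Throughout the paper, $c$ and $C$ are positive constants depending only on $N$, unless otherwise stated. By interior estimates, the derivatives of each order are bounded uniformly over $\M$. Hence $\M$ is compact, and convergence in $\M$ is smooth on compact sets. Since $\Theta=\sup_R\Theta(\cdot,R)$ is lower semicontinuous, $\M_\Lambda$ is compact too. Moreover $\Theta(0)=\infty$.

We will use repeatedly that an odd continuous $\R^m$-valued map on a closed symmetric subset of a metric space with an involution has an odd continuous extension. Indeed, it is enough to take the odd part of a Tietze extension.

\subsection{A local gradient bound}
Modica's inequality \cite{Mo1} fails for general solutions in a ball. We need the following local form of it, in which the error is proportional to $W(u)$.

\begin{lemma}\label{l-modica}
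Let $\rho\ge1$ and let $u$ solve the Allen-Cahn equation in $B_\rho(\xi_0)$, with $|u|\le1$. Then
$$\frac12|\nabla u|^2-W(u)\le\frac C\rho\,W(u)\qquad\hbox{at }\xi_0.$$
\end{lemma}

\begin{proof}
By the strong maximum principle we may assume that $|u|<1$. Write $u=v_\star(\psi)$ and $y:=|\nabla\psi|^2-1$. Then
$$\frac12|\nabla u|^2-W(u)=W(u)\,y,\qquad\Delta\psi=\sqrt2\,u\,y.$$
Bochner's formula and the inequality $|D^2\psi|^2\ge(\Delta\psi)^2/(N+1)$ give, in the set where $y>0$,
\begin{equation}\label{bochner}
\frac12\Delta y-\sqrt2\,u\,\nabla\psi\cdot\nabla y=|D^2\psi|^2+(1-u^2)(1+y)y\ge\frac{2}{N+1}\,y^2 .
\end{equation}
Let $\eta:=1-4|\xi-\xi_0|^2/\rho^2$, and suppose that $\eta^2y$ has a positive maximum $F$ on $\overline B_{\rho/2}(\xi_0)$. At the maximum point we have
$$\eta\nabla y=-2y\nabla\eta,\qquad\eta^2\Delta y\le8y|\nabla\eta|^2-y\Delta(\eta^2)\le\frac{Cy}{\rho^2},\qquad\eta|\nabla\psi|\le1+\sqrt F.$$
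Multiplying \eqref{bochner} by $\eta^2/y$ we get $F\le C\rho^{-2}+C\rho^{-1}(1+\sqrt F)$. Hence $F\le C/\rho$, and in all cases $y(\xi_0)\le C/\rho$.
\end{proof}

\subsection{The energy estimate}
For $g\in H^1(S^N)$ and $\eps>0$ we set
$$\mathcal E_\eps(g):=\int_{S^N}\Big(\frac\eps2|\nabla g|^2+\frac1\eps W(g)\Big).$$

\begin{proposition}\label{p-ball}
There is $R_0=R_0(N)$ with the following property. Let $R=1/\eps\ge R_0$, let $u\in C^2(\overline B_R)$ solve the Allen-Cahn equation with $|u|\le1$, and put $g(\theta):=u(R\theta)$ for $\theta\in S^N$. Then
$$E(u,B_r)\le\Big(1+\frac C{\sqrt R}\Big)\frac{\mathcal E_\eps(g)}{N}\,r^N\qquad\hbox{for all}\quad1\le r\le R-\sqrt R.$$
\end{proposition}

\begin{proof}
Write $E(r):=E(u,B_r)$ and $\zeta:=\frac12|\nabla u|^2-W(u)$. The tensor $e(u)I-\nabla u\otimes\nabla u$ is divergence free, and its trace is
\begin{equation}\label{trace}
Ne(u)-\zeta=\frac{N-1}2|\nabla u|^2+(N+1)W(u)\ge0.
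\end{equation}
Testing with the position vector gives the Pohozaev identity
\begin{equation}\label{poho}
\int_{B_r}\big(Ne(u)-\zeta\big)=r\int_{\partial B_r}\big(e(u)-|\partial_ru|^2\big),\qquad0<r\le R.
\end{equation}
For $r=R$ the right-hand side equals $R^N\mathcal E_\eps(g)-\frac R2\int_{\partial B_R}|\partial_ru|^2$. Furthermore, by Lemma \ref{l-modica},
\begin{equation}\label{disc}
\int_{B_r}\zeta\le\frac C{R-r}\,E(r)\qquad\hbox{for}\quad r\le R-1.
\end{equation}

Let $r_*:=R-\sqrt R$. We have no bound for $\zeta$ near $\partial B_R$, but the sign in \eqref{trace} allows us to discard $B_R\setminus B_{r_*}$. We obtain
\begin{equation}\label{top}
\Big(N-\frac C{\sqrt R}\Big)E(r_*)\le\int_{B_{r_*}}\big(Ne(u)-\zeta\big)\le\int_{B_R}\big(Ne(u)-\zeta\big)\le R^N\mathcal E_\eps(g).
\end{equation}
Next, \eqref{poho} and \eqref{disc} give, for $r\le r_*$,
$$\frac d{dr}\frac{E(r)}{r^N}=\frac1{r^N}\int_{\partial B_r}|\partial_ru|^2-\frac1{r^{N+1}}\int_{B_r}\zeta\ge-\frac C{r(R-r)}\,\frac{E(r)}{r^N}.$$
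Since $\int_1^{r_*}\frac{dr}{r(R-r)}\le\frac{2\log R}R$, it follows that
$$r^{-N}E(r)\le e^{C\log R/R}\,r_*^{-N}E(r_*)\qquad\hbox{for}\quad1\le r\le r_*.$$
Together with \eqref{top}, this proves the claim.
\end{proof}

\section{The proof of Theorem \ref{th-main}: construction and energy estimate}\label{s-main}

\subsection{The boundary data}\label{ss-data}
Let $X\to Y$ be a double cover of a finite complex. We denote its deck transformation by $x\mapsto-x$ and its class in $H^1(Y;\Z_2)$ by $\lambda$. We say that $X$ is \emph{$p$-essential} if $\lambda^p\ne0$. For instance, $S^q$ is $p$-essential for $q\ge p$.

Let $N\ge2$. The mod $2$ boundaries in $S^N$ are doubly covered by the sets of finite perimeter. A \emph{$p$-sweepout} is a flat-continuous map from a finite cubical complex $Y$ to the mod $2$ boundaries, with no concentration of mass, for which the induced double cover of $Y$ is $p$-essential. The width $\omega_p$ is the infimum, over all $p$-sweepouts, of the supremum of the mass \cite{MN,LMN}.

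The restrictions to $S^N$ of the polynomials of degree at most $k$ form a space of dimension $h(k)$. The boundaries $\partial\{P<0\}$, with $[P]$ in the associated projective space, form an $(h(k)-1)$-sweepout \cite{Gu,CM}. Almost every great circle meets such a boundary in at most $2k$ points, so Crofton's formula gives the well-known bound \eqref{poly}. For $N=1$, \eqref{poly} holds by definition.

We use the following result of Dey \cite[Theorem 1.2]{Dey}; for the case $N=2$ see \cite[Section 2]{CM}.

\medskip\noindent\textbf{Theorem A.} {\it Let $N\ge2$, $p\ge1$ and $\delta>0$. For every sufficiently small $\eps>0$ there are a $p$-essential space $X$ and an odd continuous map $X\ni x\mapsto g_x\in H^1(S^N)$ such that $\sup_X\mathcal E_\eps(g_x)\le c_\star(\omega_p+\delta)$.}

\begin{lemma}\label{l-data}
Let $N,p\ge1$ and $\delta>0$. For every sufficiently small $\eps>0$ there are a $p$-essential space $X$ and an odd continuous map $X\ni x\mapsto g_x\in C^3(S^N)$ such that $|g_x|\le1$ and $\mathcal E_\eps(g_x)\le c_\star(\omega_p+2\delta)$ for all $x\in X$.
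\end{lemma}

\begin{proof}
First we find an odd family which is continuous in $L^2(S^N)$ and has energy at most $c_\star(\omega_p+\delta)$. For $N\ge2$ this is given by Theorem A.

For $N=1$, let $k:=\lceil p/2\rceil$ and let $X\cong S^{2k}$ be the unit sphere of the real trigonometric polynomials of degree at most $k$. The complex zero set $Z_T$ of $T\in X$ has at most $2k$ points $z_j$ modulo $2\pi$. Set
$$\rho_T(\theta):=\operatorname{sign}T(\theta)\,\min\{1,\operatorname{dist}(\theta,Z_T)\},\qquad g_T:=v_\star(\rho_T/\eps).$$
The function $\rho_T$ is $1$-Lipschitz and odd in $T$. By Hurwitz's theorem it depends continuously on $T$. The integrand of $\mathcal E_\eps(g_T)$ is at most
$$\frac1\eps\,v_\star'\Big(\frac{\rho_T}\eps\Big)^2\le\frac1\eps\,v_\star'\Big(\frac1\eps\Big)^2+\frac1\eps\sum_jv_\star'\Big(\frac{\operatorname{dist}_{S^1}(\theta,\operatorname{Re}z_j)}\eps\Big)^2.$$
Hence $\mathcal E_\eps(g_T)\le2kc_\star+o(1)$ as $\eps\to0$, uniformly in $T$, as required.

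Now fix $\eps$ and truncate $g_x$ at the levels $\pm1$. This preserves oddness and $L^2$-continuity, and does not increase the energy. Then apply the heat semigroup $e^{\tau\Delta}$ of $S^N$. It maps $L^2$ continuously into $C^3$, preserves the bound $|g|\le1$, and does not increase the Dirichlet integral. Since $\|e^{\tau\Delta}g-g\|_{L^2}\le\sqrt\tau\,\|\nabla g\|_{L^2}$, the potential term increases by less than $c_\star\delta$, uniformly on $X$, if $\tau>0$ is small.
\end{proof}

\subsection{A Borsuk-Ulam theorem for fixed points}

\begin{lemma}\label{l-BU}
Let $X$ be $p$-essential and let $\mathcal B$ be a Banach space. Let $T:X\times\mathcal B\to\mathcal B$ be continuous, with relatively compact range, and such that $T(-x,-w)=-T(x,w)$. Let $\Psi:\mathcal B\to\R^p$ be odd and continuous. Then there is $(x,w)\in X\times\mathcal B$ with $w=T(x,w)$ and $\Psi(w)=0$.
\end{lemma}

\begin{proof}
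Let $K$ be the closure of the range of $T$. For each $j\ge1$, take a Schauder projection $\pi_j$ from $K$ into a finite dimensional subspace $\mathcal B_j$, with $\|\pi_jv-v\|\le1/j$ on $K$. Replacing $\pi_j$ by its odd part, we may assume that it is odd. Identify $\mathcal B_j$ with $\R^D$ and choose $M>\sup|\pi_jT|$. Let $\chi:[0,2M]\to[0,1]$ be continuous, with $\chi=1$ on $[0,M]$ and $\chi(2M)=0$. Consider
$$s(x,w):=\big(w-\chi(|w|)\,\pi_jT(x,w),\ \chi(|w|)\,\Psi(w)\big),\qquad x\in X,\quad|w|\le2M.$$

Let $L\to Y$ be the real line bundle associated with $X\to Y$, so that $w_1(L)=\lambda$. The quotient of the domain of $s$ by $(x,w)\mapsto(-x,-w)$ is the disc bundle $\mathbb D$ of $L^{\oplus D}$. Since $s$ is odd, it defines a section of the pull-back of $L^{\oplus D}\oplus L^{\oplus p}$ to $\mathbb D$. On the sphere bundle $\partial\mathbb D$ this section is $(w,0)$. By the product formula, its relative mod $2$ Euler class is
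$$U\smile\lambda^p\in H^{D+p}(\mathbb D,\partial\mathbb D;\Z_2),$$
where $U$ is the Thom class of $L^{\oplus D}$. By the Thom isomorphism this class is not zero. Therefore $s$ has a zero $(x_j,w_j)$.

The first component of $s$ gives $|w_j|<M$. Hence $w_j=\pi_jT(x_j,w_j)$ and $\Psi(w_j)=0$. Since $X$ and $K$ are compact, a subsequence of $(x_j,w_j)$ converges to the required pair.
\end{proof}

\subsection{Conclusion of the proof}
Extend $\Phi$ to an odd continuous map on $C(\R^{N+1})$, with the topology of locally uniform convergence. Fix $\delta>0$ and a small $\eps>0$, let $R:=1/\eps$, and let $X$ and $g_x$ be given by Lemma \ref{l-data}.

Set $f(s):=s-s^3$ for $|s|\le1$ and $f(s):=0$ otherwise. For $x\in X$ and $w\in\mathcal B:=C(\overline B_R)$, let $T(x,w)$ be the solution $v$ of
$$-\Delta v=f(w)\quad\hbox{in }B_R,\qquad v(R\theta)=g_x(\theta)\quad\hbox{for }\theta\in S^N.$$
The map $T$ is continuous and odd. Its range is bounded in $C^{1,1/2}(\overline B_R)$, because $f$ is bounded. Define also
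$$\tilde w(\xi):=w\Big(\frac{R\xi}{\max\{R,|\xi|\}}\Big),\qquad\Psi(w):=\Phi(\tilde w).$$

Lemma \ref{l-BU} gives $x\in X$ and $u_R=T(x,u_R)$ with $\Phi(\tilde u_R)=0$. The function $u_R$ is harmonic in the open set $\{|u_R|>1\}$, and $|g_x|\le1$, so this set is empty. Thus $u_R$ solves the Allen-Cahn equation in $B_R$. By Schauder theory $u_R\in C^2(\overline B_R)$, and Proposition \ref{p-ball} yields
$$E(u_R,B_r)\le\Big(1+\frac C{\sqrt R}\Big)\frac{c_\star(\omega_p+2\delta)}N\,r^N\qquad\hbox{for}\quad1\le r\le R-\sqrt R.$$

Now let $\delta\to0$ and $R\to\infty$ along a sequence. By interior estimates, a subsequence of $\tilde u_R$ converges smoothly on compact sets to some $u\in\M$. We have $\Phi(u)=0$ and $E(u,B_r)\le c_\star\omega_pr^N/N$ for all $r\ge1$. Since $|S^{N-1}|=N|B^N|$, this means that $\Theta(u)\le\omega_p/|S^{N-1}|$. The estimate on all balls follows from the monotonicity formula. The last statement of the theorem follows from \eqref{poly}, with $\Phi(u):=(u(\xi_1),\dots,u(\xi_p))$. \qed

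\subsection{The sharp interface limit}
For $u\in\M$ and $R>0$ define
$$u^R(\xi):=u(R\xi),\qquad\mu_u^R:=c_\star^{-1}R\;e(u)(R\xi)\,d\xi,$$
so that $\mu_u^R(B_r)=\Theta(u,rR)|B^N|r^N$. We use the theorem of Hutchinson and Tonegawa \cite[Theorem 1]{HT} in the following form.

\medskip\noindent\textbf{Theorem B.} {\it Let $u_j\in\M_\Lambda$ and $R_j\to\infty$. Along a subsequence, $u_j^{R_j}\to\chi\in BV_{\rm loc}(\R^{N+1};\{\pm1\})$ in $L^1_{\rm loc}$, and $\mu_{u_j}^{R_j}\rightharpoonup\|V\|$ for a stationary integral $N$-varifold $V$. The multiplicity of $V$ is odd $\mathcal H^N$-a.e.\ on the reduced boundary of $\{\chi=1\}$, and even $\mathcal H^N$-a.e.\ elsewhere.}

\begin{proof}[Proof of Corollary \ref{cor-ham}]
For $R=j$, apply Theorem \ref{th-main} with $\Phi_i(u):=\int u^Rf_i$, which is continuous by dominated convergence. Apply Theorem B to the resulting solutions $u_j$ and set $A:=\{\chi=1\}$. The identities $\int u_j^jf_i=0$ and the estimate in point iii. of Theorem \ref{th-main} pass to the limit.
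\end{proof}

\section{The vanishing order}\label{s-order}

\subsection{A frequency function}
Every $u\in\M$ is real analytic, so if $u\not\equiv0$ its vanishing order at each point is finite. Since $|\Delta u|\le|u|$, the first nonzero homogeneous term of its Taylor series is harmonic. We show that a zero of order $d$ forces $u$ to be small in a ball of radius proportional to $d$.

\begin{proposition}\label{p-core}
If $u\in\M\setminus\{0\}$ has vanishing order $d\ge1$ at the origin, then
$$\int_{B_{d/2}}u^2\le\Big(\frac{2\pi d}5\Big)^{\frac{N+1}2}e^{-d/6}.$$
\end{proposition}

\begin{proof}
For $t>0$ write
$$\av\varphi:=(4\pi t)^{-\frac{N+1}2}\int_{\R^{N+1}}\varphi\,e^{-|\xi|^2/4t}\,d\xi.$$
If $\varphi$ and $\phi$ are smooth functions of $\xi$ whose derivatives have polynomial growth, then
$$\frac d{dt}\av\varphi=\frac{\av{\xi\cdot\nabla\varphi}}{2t},\qquad\av{\nabla\varphi\cdot\nabla\phi}=\Big\langle\phi\Big(\frac{\xi\cdot\nabla\varphi}{2t}-\Delta\varphi\Big)\Big\rangle.$$
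Set
$$Z:=\frac{\xi\cdot\nabla u}{2t},\qquad H:=\av{u^2},\qquad Q:=\av{u^4},\qquad D:=\av{|\nabla u|^2}.$$
Then $H'=2\av{uZ}$ and $Q'=4\av{u^3Z}$. Using \eqref{AC} we find
$$D=\av{uZ}+H-Q,\qquad(tD)'=2t\av{\nabla u\cdot\nabla Z}=2t\av{Z^2}+tH'-\frac t2Q'.$$
Therefore the quantity $J:=D-H+\frac12Q$ satisfies
$$\av{uZ}=J+\frac12Q,\qquad(tJ)'=2t\av{Z^2}-H+\frac12Q.$$

Define the frequency $\nu:=tJ/H$. Since $\av{Z^2}H\ge\av{uZ}^2$,
$$\nu'=\frac{2t\av{Z^2}-H+\frac12Q}H-\frac{2tJ\av{uZ}}{H^2}\ge-1+\frac{tQ\av{uZ}}{H^2}.$$
If $\nu>0$, then $\av{uZ}\ge J>0$, and so $\nu'\ge-1$. Moreover
$$\nu=\frac{\av{u\,\xi\cdot\nabla u}}{2H}-\frac{tQ}{2H}\longrightarrow\frac d2\qquad\hbox{as }t\to0,$$
by Taylor's formula and because $Q\le H$. Hence $\nu(t)\ge d/2-t$ for $0<t<d/2$. In this interval
$$\frac{tH'}H=\frac{2t\av{uZ}}H\ge2\nu\ge d-2t.$$

We integrate from $d/10$ to $d/2$ and use that $H\le1$. This gives
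$$H(d/10)\le e^{-(\log5-4/5)d}\le e^{-4d/5}.$$
For $t=d/10$ and $|\xi|\le d/2$ we have $e^{-|\xi|^2/4t}\ge e^{-5d/8}$. Since $\frac45-\frac58>\frac16$, the result follows.
\end{proof}

\subsection{The proof of Theorem \ref{th-order}}
\emph{Point i.} After a translation we may assume that $u$ has vanishing order $d\ge1$ at the origin. Since $W(u)\ge\frac14-\frac12u^2$, Proposition \ref{p-core} gives $E(u,B_{d/2})\ge\frac18|B_{d/2}|$ when $d\ge d_0(N)$. In this case
$$\Theta(u)\ge\Theta(u,d/2)\ge cd.$$
If $1\le d<d_0(N)$, then $u(0)=0$ and the uniform gradient bound give $\Theta(u)\ge\Theta(u,1)\ge c$. In both cases $d\le C_N\Theta(u)$.

\smallskip
\emph{Point ii.} Let $d:=\lfloor C_N\Lambda\rfloor$. By linear algebra there are points $y_1,\dots,y_{h(d)}$ at which no nonzero harmonic polynomial of degree at most $d$ vanishes simultaneously. We claim that the points $\eta y_i$ have the required property if $\eta>0$ is small.

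If not, there are $\eta_j\to0$ and $u_j\in\M_\Lambda$ such that $u_j(\eta_jy_i)=0$ for all $i$. We may assume that $u_j\to u\in\M_\Lambda$. By point i., $u$ has vanishing order $m\le d$ at the origin. Thus, for large $j$,
$$M_j:=\max_{|\alpha|\le m}\eta_j^{|\alpha|}|\partial^\alpha u_j(0)|\ge a\,\eta_j^m,$$
with $a>0$ independent of $j$. The functions $v_j(y):=u_j(\eta_jy)/M_j$ differ from their Taylor polynomials of degree $m$ by $O(\eta_j|y|^{m+1})$. Hence a subsequence converges locally uniformly to a nonzero polynomial $P$ of degree at most $m$. Since $|\Delta v_j|\le\eta_j^2|v_j|$, the polynomial $P$ is harmonic. It vanishes at every $y_i$, which is a contradiction. \qed

\section{The genus of the space of solutions}\label{s-genus}

In this section we prove Theorem \ref{th-genus}.

\subsection{The two-sided estimate}
Let $k:=\lfloor\Lambda\rfloor$ and $p<h(k)$. Every odd continuous map $\M_\Lambda\to\R^p$ extends to $\M$. By Theorem \ref{th-main} and \eqref{poly}, it has a zero in $\M_k\subset\M_\Lambda$. Therefore $\gamma(\M_\Lambda)\ge h(k)$.

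On the other hand, evaluation at the points given by Theorem \ref{th-order} is an odd continuous map with no zero in $\M_\Lambda$. Hence $\gamma(\M_\Lambda)\le h(\lfloor C_N\Lambda\rfloor)$. This proves point i.

\subsection{The planar case}
Let $N=1$. Suppose that, in Theorem B, $\Theta(u_j,rR_j)\to\ell$ for every $r>0$. Then $V$ has constant density ratio $\ell$, so it is a cone. Thus it consists of $2\ell$ half-lines from the origin, counted with multiplicity. The function $\chi$ is constant in each complementary sector and changes sign exactly across the half-lines of odd multiplicity. It follows that $2\ell$ is even. Taking $u_j=u$, we recover the known fact that finite densities in the plane are integers.

It remains to show that $\gamma(\M_k)\le2k+1$ for all integers $k\ge0$. We argue by induction, starting from $\M_0=\{\pm1\}$. Let $k\ge1$ and let $F:\M_k\to\R^{2k-1}$ be odd and continuous, with no zero in $\M_{k-1}$. The set $K:=F^{-1}(0)$ is compact and $\Theta\equiv k$ on $K$. By Dini's theorem,
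\begin{equation}\label{dini}
\Theta(\cdot,R)\to k\quad\hbox{uniformly on }K\hbox{ as }R\to\infty.
\end{equation}

Let $\mathcal Z$ be the space of pairs $(\mu,\chi)$, where $\mu$ is a positive measure on $\overline B_1$ of mass at most $2k$ and $\chi\in L^1(B_1)$. With the weak topology on the first factor, $\mathcal Z$ is metrisable. It carries the involution $(\mu,\chi)\mapsto(\mu,-\chi)$. To $(\theta_1,\dots,\theta_{2k})\in(\R/4\pi\Z)^{2k}$ we associate the trigonometric polynomial
$$T(\theta):=\prod_{i=1}^{2k}\sin\frac{\theta-\theta_i}2$$
and the pair $(\mu,\chi)\in\mathcal Z$, where $\mu$ is the sum of the length measures of the radii with angles $\theta_i$ and $\chi(re^{i\theta}):=\operatorname{sign}T(\theta)$. These pairs form a compact symmetric set $\mathcal C\subset\mathcal Z$.

Both $T$ and $(\mu,\chi)$ depend continuously on the angles, and $(\mu,\chi)$ determines $T$. So the coefficient of $e^{ik\theta}$ in $T$ defines an odd continuous map $G:\mathcal C\to\mathbb C$, with $|G|=4^{-k}$. Extend $G$ to an odd continuous map on $\mathcal Z$.

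By \eqref{dini} and the description of the limits given above, if $u_j\in K$ and $R_j\to\infty$, then a subsequence of $(\mu_{u_j}^{R_j},u_j^{R_j})$ converges in $\mathcal Z$ to a point of $\mathcal C$. Therefore there is $R$ such that $G(\mu_u^R,u^R)\ne0$ for all $u\in K$. The map
$$\M_k\ni u\longmapsto\big(F(u),G(\mu_u^R,u^R)\big)\in\R^{2k+1}$$
is odd and continuous, and it has no zero. This proves point ii.

\subsection{Solutions with no continuous symmetry}
Let $N\ge2$. Denote by $\mathcal H_j(\R^n)$ the space of homogeneous harmonic polynomials of degree $j$ in $\R^n$, and set
$$m_j:=\dim\mathcal H_j(\R^N)+\dim O(N+1)+1\le C(1+j)^{N-2}.$$
Let $\mathcal S_j$ be the set of nonzero elements of $\mathcal H_j(\R^{N+1})$ which are constant along some direction. It is the image of $O(N+1)\times(\mathcal H_j(\R^N)\setminus\{0\})$, a manifold of dimension less than $m_j$, under a smooth map. By Sard's theorem, almost every linear map $L_j:\mathcal H_j(\R^{N+1})\to\R^{m_j}$ has no zero in $\mathcal S_j$. We fix one such map for each $j$.

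Choose affinely independent points $\xi_0,\dots,\xi_{N+1}$. Let $P_j(u,\xi)$ be the harmonic component of the homogeneous term of degree $j$ in the Taylor series of $u$ at $\xi$. Let $K$ be the set of those $u\in\M_k$ which satisfy the following conditions:
\begin{itemize}
\item[(a)] $L_jP_j(u,\xi_i)=0$ for $0\le j\le C_Nk$ and $0\le i\le N+1$;
\item[(b)] $u$ vanishes at the points given by Theorem \ref{th-order} for $\Lambda=ck$.
\end{itemize}
There are at most $Ck^{N-1}$ scalar equations in (a) and $h(\lfloor C_Nck\rfloor)$ in (b). If $c$ is small and $k\ge k_0$, their total number $q$ is at most $h(k)/2$. Thus $K$ is the zero set of an odd continuous map $\Phi:\M_k\to\R^q$.

Let $F:\M_k\to\R^m$ be odd and continuous, with no zero in $K$. Then $(\Phi,F)$ has no zero in $\M_k$, so $q+m\ge h(k)$ by point i. Hence $\gamma(K)\ge h(k)/2$. By (b), every $u\in K$ has $\Theta(u)>ck$.

Finally, suppose that $u\in K$ satisfies $\mathcal X\cdot\nabla u=0$ for a nonzero Killing field $\mathcal X$. Since $\mathcal X$ is affine, $a:=\mathcal X(\xi_i)\ne0$ for some $i$. Let $P$ be the first nonzero homogeneous term of the Taylor series of $u$ at $\xi_i$. It is harmonic, and by Theorem \ref{th-order} its degree $j$ is at most $C_Nk$. The lowest order term of $\mathcal X\cdot\nabla u=0$ gives $a\cdot\nabla P=0$. So $P=P_j(u,\xi_i)$ belongs to $\mathcal S_j$, which contradicts (a). This proves point iii. \qed

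\end{document}
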